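\documentclass[12pt]{article}
\title{Universality of the Brieskorn-Slodowy diagram}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amsmath,amssymb,amscd}
\def\C{{\mathbf C}}
\def\Q{{\mathbf Q}}
\def\O{{\mathcal O}}
\def\X{{\mathcal X}}
\def\Y{{\mathcal Y}}
\def\N{{\mathcal N}}
\def\g{{\mathfrak g}}
\def\h{{\mathfrak h}}
\def\k{{\mathfrak k}}
\def\n{{\mathfrak n}}
\def\p{{\mathfrak p}}
\def\tr{\operatorname{tr}}
\def\Pic{\operatorname{Pic}}
\def\Hom{\operatorname{Hom}}
\def\Spec{\operatorname{Spec}}
\begin{document}
\maketitle

\begin{center}
{\bf Introduction}
\end{center}

Let $(Y,\omega)$ be a conical symplectic variety, and let $X \to Y$ be a projective $\Q$-factorial terminalization. Namikawa ([Na 1], [Na 2]; see also [Na 3], Remark 10) showed that the universal Poisson deformations of $X$ and $Y$ form a $\C^*$-equivariant diagram
\begin{equation}\label{nam}
\begin{CD}
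\X @>>> \Y \\
@VVV @VVV \\
\h @>>> \h/W,
\end{CD}
\end{equation}
where $\h$ is a vector space and $W$ is a Weyl group. Its model comes from Lie theory. Put $G = GL_N$ and $\g = \mathfrak{gl}_N$. Let $P \subset G$ be a group of block upper triangular matrices. Let $r(\p)$ be the space of those block upper triangular matrices whose diagonal blocks are scalar, and let $\k(\p)$ be its diagonal part. Then one has the Brieskorn-Slodowy diagram
\begin{equation}\label{bs}
\begin{CD}
G \times^P r(\p) @>>> \g \\
@VVV @VVV \\
\k(\p) @>>> \C^N/S_N.
\end{CD}
\end{equation}

For some $Y$ it is known that (\ref{nam}) really comes from a Lie algebra. This was proved for ADE surface singularities by Brieskorn and Slodowy ([Br], [Slo]), for birational Springer maps by Namikawa ([Na 2], Theorem (2.8)), and for most Slodowy slices by Lehn, Namikawa and Sorger [LNS]. Maffei [Maf] identified the quiver varieties of type $A$ with slices in nilpotent orbit closures. Each of these results concerns a special class of varieties. A general symplectic singularity comes with no Lie algebra, and it need not have any Hamiltonian symmetry.

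The purpose of this paper is to show that no special class is needed: {\em every symplectic singularity, together with its universal Poisson deformation, is found inside $\mathfrak{gl}_N$.}

In \S 1 we prove that the affine symplectic varieties with an exact form are precisely the normal symplectic subvarieties of nilpotent orbit closures of type $A$ (Theorem (1.1)). One can arrange that a given resolution is the strict transform under the Springer resolution. In particular, every germ of a symplectic variety occurs in a nilpotent orbit closure (Corollary (1.6)).

In \S 2 we prove the main result, Theorem (2.6). For every conical symplectic variety there is a $\C^*$-equivariant closed embedding $\Y \to \mathfrak{gl}_N$ under which each fibre becomes a symplectic subvariety of an adjoint orbit closure. The covering $\h \to \h/W$ is the splitting cover of the characteristic polynomial. If $X$ is smooth, then $\X$ embeds symplectically in $G \times^P r(\p)$, so the simultaneous resolution (\ref{nam}) is a restriction of (\ref{bs}).

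The matrices are supplied by algebraic $K$-theory. A nilpotent matrix over a ring $R$ gives a class in Bass's group $NK_1(R)$. Corti\~nas, Haesemeyer, Walker and Weibel [CHWW] discovered that this group contains the $cdh$ 1-forms modulo the K\"ahler forms. We show by an invariance argument that the form attached to a nilpotent matrix is necessarily a pull-back of the Liouville form of the nilpotent cone. In a Poisson deformation the symplectic form is no longer exact, and the matrix must acquire eigenvalues which produce the periods. This is the harder part. We construct the required $K$-theory class from a hyperplane arrangement in the base, using the motivic cohomology of Elmanto and Morrow [E-M].

Theorem (1.1) may be seen as an algebraic and singular counterpart of Tischler's embedding theorem [Ti]. The canonical 1-form of the nilpotent cone is also studied as an $h$-form in [Kj]. Our embeddings preserve symplectic forms, but in general they are neither Poisson maps nor transversal slices. This cannot be avoided, since slices of type $A$ always have crepant resolutions. The proof gives no bound for $N$.

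{\bf Terminologies}.
(i) Varieties are irreducible and defined over $\C$. A {\em symplectic variety} [Be] is a normal variety with a symplectic form on its regular part which extends to a resolution. It has rational Gorenstein singularities. An affine variety is a {\em cone} if its ring is non-negatively graded with $\C$ in degree $0$. A symplectic variety is {\em conical} if it is a cone and $\omega$ has weight $\ell > 0$. We call a normal variety {\em klt} if it is klt for some boundary. Finite quotients of klt varieties are klt.

(ii) The {\em Kostant-Kirillov form} $\omega_O$ on the adjoint orbit $O$ of $x \in \g$ is the 2-form whose pull-back by $g \mapsto gxg^{-1}$ is $d\tr(xg^{-1}dg)$.

(iii) A matrix $A$ of functions on a cone is {\em homogeneous of weight $\ell$} if there is a diagonal one-parameter subgroup $\gamma$ such that
$$A(\tau\cdot z) = \tau^{\ell}\gamma(\tau)A(z)\gamma(\tau)^{-1} \quad (\tau \in \C^*).$$
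This is the kind of $\C^*$-action which one has on a Slodowy slice.

(iv) We write $\Omega^p_h$ for the sheaf of {\em $h$-forms} of Huber and J\"order [H-J], and we use the following of its properties. These forms can be pulled back by all morphisms. On smooth varieties they are the usual forms, with the usual cohomology. On a klt variety $Y$ one has $\Omega^p_h(Y) = \Gamma(Y_{reg},\Omega^p)$ ([H-J], Theorem 2, based on [GKKP]). The pull-back by a projective morphism with rationally chain connected fibres is bijective (ibid., \S 5). A projective resolution of a klt variety is such a morphism [H-M]. The cohomology $H^i_h(Y,\Omega^p)$ agrees with $cdh$-cohomology and is computed by the Du Bois complex. Since klt singularities are rational, and hence Du Bois [Kov], they satisfy $H^i_h(Y,\O) = H^i(Y,\O)$.

\begin{center}
{\bf 1. Symplectic varieties in nilpotent orbit closures}
\end{center}

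{\bf Theorem (1.1)}. {\em Let $Y$ be a normal affine variety with a symplectic form $\omega$ on $Y_{reg}$. The following are equivalent.

{\rm (a)} $Y$ is a symplectic variety, and $\omega = d\theta$ for an algebraic 1-form $\theta$ on $Y_{reg}$.

{\rm (b)} There are a nilpotent orbit $O$ in some $\mathfrak{gl}_N$ and a closed embedding $Y \subset \bar{O}$ such that $Y \cap O = Y_{reg}$ and $\omega_O\vert_{Y_{reg}} = \omega$.

Assume {\rm (a)}, and let $\tilde{Y} \to Y$ be a projective resolution which is an isomorphism over $Y_{reg}$. Then the embedding can be chosen so that $\tilde{Y}$ is the strict transform of $Y$ under a Springer resolution $T^*(G/P) \to \bar{O}$.}

Note that a conical symplectic variety satisfies (a), since one can contract $\omega$ with the Euler vector field.

{\em Proof of Theorem}. The proof has five steps.

{\bf 1} ({\em Outline of the proof}): In {\bf 2} we attach an $h$-form $\vartheta_A$ to each nilpotent matrix $A$ of functions. In {\bf 3} we prove that every $h$-form of degree one on a klt affine variety is obtained in this way. In {\bf 4} we enlarge $A$ so that it preserves a flag of subbundles on $\tilde{Y}$. In {\bf 5} we put $A$ in general position. Steps {\bf 2}, {\bf 3} and {\bf 4} are stated in the generality needed in \S 2.

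{\bf 2} ({\em Liouville forms}): Let $\N \subset \g$ be the nilpotent cone and $B \subset G$ the upper triangular subgroup. The Liouville form of $T^*(G/B) = G \times^B \n$ is $\tr(xg^{-1}dg)$. Since $\N$ is klt, this is the pull-back of a unique $h$-form $\vartheta$ on $\N$. A nilpotent matrix $A$ of functions on a variety $M$ is a morphism $M \to \N$. We put $\vartheta_A := A^*\vartheta$.

Let $A$ be any matrix of functions on $M$. A {\em triangularization} of $A$ is an expression $A = gxg^{-1}$ on a smooth open subset of $M$, with $x$ upper triangular. We put $\vartheta(g) := \tr(xg^{-1}dg)$. If $b$ takes values in $B$, then
\begin{equation}\label{change}
\vartheta(gb) = \vartheta(g) + \sum_i x_{ii}\, d\log b_{ii}.
\end{equation}
If $A$ is nilpotent, then a triangularization lifts $A$ to $T^*(G/B)$. Hence $\vartheta(g) = \vartheta_A$ for every triangularization. It follows that
\begin{equation}\label{linear}
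\vartheta_{A \oplus A'} = \vartheta_A + \vartheta_{A'}, \qquad \vartheta_{fA} = f\vartheta_A
\end{equation}
for any function $f$, and that $\vartheta_A = 0$ if $A$ is strictly upper triangular. Let $E$ be the nilpotent upper triangular Jordan block of size $2$. A direct computation gives
\begin{equation}\label{exact}
\vartheta_{gEg^{-1}} = df \quad \text{for } g = \begin{pmatrix} 1 & 0 \\ f & 1 \end{pmatrix}.
\end{equation}
Thus every K\"ahler 1-form on an affine variety is of the form $\vartheta_A$.

{\bf Lemma (1.2)}. {\em If $A: M \to \g$ takes values in one adjoint orbit $O$, then $d\vartheta(g) = A^*\omega_O$ for every triangularization.}

{\em Proof}. The entries $x_{ii}$ are constant. By (\ref{change}), $d\vartheta(g)$ is unchanged if $g$ is replaced by $gb$. After shrinking $M$, we may therefore assume that the semisimple part $x_s$ of $x$ is diagonal. Let $A = A_s + A_n$ be the Jordan decomposition. Then $\vartheta(g) = \vartheta_{A_n} + \tr(x_sg^{-1}dg)$, and the differential of the last term is the pull-back of a Kostant-Kirillov form by $A_s$. So $d\vartheta(g)$ depends only on $A$. \'Etale locally there is a triangularization with $x$ constant. For this one the assertion is the definition of $\omega_O$. Q.E.D.

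{\bf 3} ({\em Nilpotent matrices from $K$-theory}): For an affine variety $S$, put
$$Q(S) := \mathrm{Coker}[\Gamma(S,\Omega^1_S) \to \Omega^1_h(S)].$$
Let $K_1^{(2)}(S)$ be the summand of $K_1(S)\otimes\Q$ of Adams weight $2$. Let $H^i(S,\Q(j))$ be the $\mathbf{A}^1$-invariant ($cdh$) motivic cohomology.

{\bf Lemma (1.3)}. {\em For klt affine varieties $S$ there is a natural exact sequence
$$H^2(S,\Q(2)) \to Q(S) \stackrel{\partial}\to K_1^{(2)}(S) \to H^3(S,\Q(2)) \stackrel{o}\to H^1_h(S,\Omega^1).$$
Moreover $d(o(\xi)) \in H^1_h(S,\Omega^2)$ is, up to sign, the Hodge class of $\xi$.}

{\em Proof}. Elmanto and Morrow ([E-M], Theorems 1.1, 1.6) construct a complex $\Q(2)^{mot}(S)$ whose third cohomology is $K_1^{(2)}(S)$, and a cartesian square
$$\begin{CD}
\Q(2)^{mot}(S) @>>> R\Gamma(S,\widehat{L\Omega}{}^{\geq 2}_{/\Q}) \\
@VVV @VVV \\
R\Gamma(S,\Q(2)) @>>> R\Gamma_{cdh}(S,\widehat{L\Omega}{}^{\geq 2}_{/\Q}).
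\end{CD}$$
The bottom map is the de Rham cycle class. The whole complex $\widehat{L\Omega}$ satisfies $cdh$ descent. So the connecting map identifies the cone of the right column with $C[-1]$, where $C$ is the cone of $R\Gamma(S,L\Omega^{<2}_{/\Q}) \to R\Gamma_{cdh}(S,\Omega^{<2}_{/\Q})$ (ibid., \S 1.2).

We have $R\Gamma_{cdh}(S,\O) = \O(S)$. Hence the terms $\O$ and $\O\otimes\Omega^1_{\C/\Q}$ contribute nothing to $C$, and $C[1]$ is the cone of $L_{S/\C} \to R\Gamma_{cdh}(S,\Omega^1_{/\C})$. Since $S$ is affine, $H^1(C) = Q(S)$ and $H^2(C) = H^1_h(S,\Omega^1)$. This gives the exact sequence. The connecting map followed by the projection to $\Omega^2$ is $d$, which gives the last assertion. Q.E.D.

We shall also use {\em Higman's trick}. Let $g = 1 + g_1s + \dots + g_ks^k$ be a matrix over $R[s]$. Let $A$ be the block matrix with first row $(-g_1,\dots,-g_k)$, with identity blocks just below the diagonal, and with zeros elsewhere. Then $1-sA$ is obtained from $g \oplus 1$ by elementary operations over $R[s]$. If the entries of each $g_j$ have weight $j$, then $A$ is homogeneous of weight $1$.

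{\bf Proposition (1.4)}. {\em Let $Y$ be a klt affine variety and let $\eta \in \Omega^1_h(Y)$. Then $\eta = \vartheta_A$ for some nilpotent matrix $A$ of functions on $Y$. If $Y$ is a cone and $\eta$ has weight $1$, then $A$ can be chosen homogeneous of weight $1$.}

{\em Proof}. Let $s$ be the coordinate of $\mathbf{A}^1$. Then $Q(Y \times \mathbf{A}^1) = Q(Y)[s]$. By Lemma (1.3) and $\mathbf{A}^1$-invariance, $\partial$ maps $sQ(Y)[s]$ isomorphically onto the kernel of the restriction $K_1^{(2)}(Y \times \mathbf{A}^1) \to K_1^{(2)}(Y)$ to $s=0$. This is a case of the main theorem of [CHWW].

For a nilpotent matrix $A$, take the part of weight $2$ of the class $[1-sA]$, apply $\partial^{-1}$, and let $\rho(A) \in Q(Y)$ be the coefficient of $s$. This construction commutes with pull-backs. So $\rho(A) = A^*\rho(U)$, where $U$ is the tautological matrix on $\N$.

Conjugate matrices have the same class in $K_1$. Hence $\rho(U)$ is $G$-invariant, and it lifts to a $G$-invariant $h$-form on $\N$. Such a form is determined by its value at a regular nilpotent element $e$. This value is a linear form $[a,e] \mapsto \tr(za)$, where $z$ commutes with the stabilizer of $e$ and $\tr z = 0$. Thus $z = \sum_{k \geq 1} c_ke^k$, and the invariant form is $\sum c_k\vartheta_{U^k}$. We conclude that
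\begin{equation}\label{univ}
\rho(A) = \sum_{k \geq 1} c_k\vartheta_{A^k} \quad \text{in } Q(Y),
\end{equation}
with constants $c_k$ which depend only on the size of $A$.

For some $m > 0$, the class $m\partial(s\eta)$ is represented by an invertible matrix $g$ over $\O(Y)[s]$. We may assume $g(0) = 1$, and then $g = 1 - sA$ by Higman's trick. The matrix $A$ is nilpotent because $g$ is invertible, and $\rho(A) = m\eta$. The first assertion now follows from (\ref{univ}), (\ref{linear}) and (\ref{exact}).

In the homogeneous case we use the homotopy trick of Swan and Weibel. Let $h(y,s) = s\cdot y$. Then $h^*\eta - s\eta$ is a regular function times $ds$, so it is a K\"ahler form. Represent $m\partial(\eta)$ by a matrix $g'$ over $\O(Y)$. Then $g := h^*g'$ represents $m\partial(s\eta)$, and its coefficient of $s^j$ has weight $j$. So the resulting $A$ is homogeneous of weight $1$, and $\vartheta_{A^k}$ has weight $k$. The part of weight $1$ of (\ref{univ}) shows that $m\eta - c_1\vartheta_A$ is a K\"ahler form of weight $1$. Such a form is $df$ with $f$ of weight $1$, and then the matrix in (\ref{exact}) is homogeneous of weight $1$. Q.E.D.

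{\bf 4} ({\em Invariant flags}): A nilpotent matrix preserves a flag at the generic point, but this flag may not extend to a given resolution. The next lemma removes the difficulty.

{\bf Lemma (1.5)}. {\em Let $\tilde{Z} \to Z = \Spec R$ be a projective resolution of a klt affine variety. Let $A$ be a matrix over $R$ with $p(A) = 0$, where $p = (t-\chi_1)\cdots(t-\chi_m)$ and $\chi_i \in R$. Let $C_p$ be the companion matrix of $p$. Then, for some $k$, the matrix $A \oplus C_p^{\oplus k}$ preserves a flag of subbundles on $\tilde{Z}$, and acts on each graded piece as one of the $\chi_i$. If all data are $\C^*$-equivariant, the flag can be chosen equivariant.}

{\em Proof}. Put $\O_p := \O_{\tilde Z}[t]/(p)$ and $p_i := (t-\chi_1)\cdots(t-\chi_i)$. Call an $\O_p$-module {\em flagged} if it is a successive extension of vector bundles, on each of which $t$ acts as some $\chi_i$. Let $K_0$ be the trivial bundle with $t = A$. We must show that $K_0 \oplus \O_p^k$ is flagged for some $k$.

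(i) Let $K$ be a coherent $\O_p$-module with a filtration $0 = K^0 \subset \dots \subset K^m = K$ such that $(t-\chi_i)K^i \subset K^{i-1}$. The module $K_0$ has such a filtration, by the kernels of the $p_i(A)$. Choose surjections $N_i \to K^i$ from vector bundles whose duals are globally generated and have no higher cohomology. Put $F := \bigoplus_i N_i[t]/(p_i)$. Let $F^j$ be the sum of the summands with $i \le j$ and of the multiples of $p_i/p_j$ in the other summands. Then $F$ is flagged, and each $F^j \to K^j$ is surjective. The kernel of $F \to K$ has an induced filtration, whose graded pieces are syzygies of those of $K$.

Repeating this, we get exact sequences
$$0 \to K_{j+1} \to F_j \to K_j \to 0$$
with $F_j$ flagged. Since $\tilde Z$ is smooth, $K_j$ is flagged for large $j$. All $K_j$ are vector bundles. By the dual sequences and the vanishing of $H^{>0}(\tilde{Z},\O)$, each $K_j^{\vee}$ is globally generated and has no higher cohomology.

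(ii) Let $K$ be flagged with $K^{\vee}$ globally generated. We claim that $K$ embeds in some $\O_p^l$ with flagged cokernel. Regard $K \otimes_{\O} \O_p$ as an $\O_p$-module through the second factor, and put $t' = t \otimes 1$, $t'' = 1 \otimes t$. The map
$$K \to K \otimes_{\O}\O_p, \qquad v \mapsto \frac{p(t')-p(t'')}{t'-t''}\,(v \otimes 1)$$
is $\O_p$-linear, injective and functorial in $K$. If $t = \chi_i$ on $K$, its cokernel is $K \otimes_{\O} \O[t]/(p/(t-\chi_i))$. Hence the cokernel is flagged for every flagged $K$. It remains to embed $K$ as a subbundle of $\O^l$ and to tensor this embedding with $\O_p$.

(iii) Suppose that $K := K_{j+1} \oplus \O_p^k$ is flagged. Push out the sequence $0 \to K \to F_j \oplus \O_p^k \to K_j \to 0$ by the embedding of (ii). We get an exact sequence $0 \to \O_p^l \to F' \to K_j \to 0$ with $F'$ flagged. Since $\O_p \cong \mathcal{H}om_{\O}(\O_p,\O)$, we have
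$$\mathrm{Ext}^1_{\O_p}(K_j,\O_p) = H^1(\tilde{Z},K_j^{\vee}) = 0.$$
So $K_j \oplus \O_p^l \cong F'$ is flagged, and we finish by descending induction on $j$. In the equivariant case all choices can be made equivariantly, because $\C^*$ is reductive. Q.E.D.

{\bf 5} ({\em Construction of the embedding}): Assume (b). The embedding is a nilpotent matrix $A$, and $\omega = d\vartheta_A$ by Lemma (1.2). An $h$-form is regular on every resolution. So (a) holds.

Assume (a), and put $d = \dim Y$. Let $y_1,\dots,y_r$ generate $\O(Y)$. Choose a locally closed embedding $\tilde{Y} \to \mathbf{P}^a$, given by a line subbundle of $\O^{a+1}$. Let $A$ be the direct sum of the following matrices:

(i) the zero matrix on $\O^{a+1}$, with the flag given by this line bundle;

(ii) the matrices $y_1E,\dots,y_rE$, with their constant flags;

(iii) a nilpotent matrix with Liouville form $\theta$ (Proposition (1.4)), enlarged by constant Jordan blocks so that it has a flag on $\tilde Y$ (Lemma (1.5)).

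Putting these flags one after another, we get a flag $V_{\bullet}$ on $\tilde{Y}$ with $AV_i \subset V_{i-1}$. We have $\vartheta_A = \theta$. We then add to the graded pieces trivial direct summands on which $A = 0$, until their ranks satisfy $b_i - b_{i+1} \geq 2d + r$.

The flag defines a locally closed embedding $\varphi: \tilde{Y} \to G/P$. The bundle $\mathcal{T} := \varphi^*T^*(G/P)$ consists of the endomorphisms which lower $V_{\bullet}$, and $A$ is a section of it. The codifferential $\mathcal{T} \to \Omega^1_{\tilde Y}$ is surjective, and it sends each section to its Liouville form. Let $\mathcal{T} \to \O^r$ record the matrix entries at the positions of $y_1,\dots,y_r$. The corresponding elementary matrices are sections of $\mathcal{T}$ with zero Liouville form. So $\mathcal{T} \to \Omega^1_{\tilde Y} \oplus \O^r$ is surjective, and its kernel $\mathcal{K}$ is a subbundle of corank $d+r$.

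Since $Y$ is affine, a finite-dimensional space $\Sigma$ of global sections generates $\mathcal{K}$ over $Y_{reg}$. In a fibre of $\mathcal{T}$, consider the locus where some induced map $V_{i+1}/V_i \to V_i/V_{i-1}$ is not injective. It has codimension greater than $2d+r$. Hence it meets a translate of the fibre of $\mathcal{K}$ in codimension greater than $d$. For general $\sigma \in \Sigma$, the section $A' := A + \sigma$ therefore avoids this locus over $Y_{reg}$. Then $V_i = \mathrm{Ker}(A')^i$ over $Y_{reg}$. This means that $A'$ maps $Y_{reg}$ into the Richardson orbit $O$ of $P$.

The $y_k$ are entries of $A'$, so $A': Y \to \bar{O}$ is a closed embedding. Since $\vartheta_{A'} = \theta$, the form $\omega_O$ restricts to $\omega$. The map $(\varphi,A'): \tilde{Y} \to T^*(G/P)$ is a closed embedding, and its image is the strict transform of $Y$.

Finally, let $y \in Y \cap O$. Near $y$ the generator $\omega^{d/2}$ of the canonical sheaf is a K\"ahler form. So $\Omega^d_Y/\text{torsion}$ is invertible at $y$, and the Nash blow-up is an isomorphism there. By Nobile's theorem [No], $Y$ is smooth at $y$. (End of the proof of Theorem (1.1))

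{\bf Corollary (1.6)}. {\em The analytic germ $(Y,y)$ of any symplectic variety embeds in a nilpotent orbit closure $\bar{O} \subset \mathfrak{gl}_N$ in such a way that it meets $O$ and that $\omega_O$ restricts to $\omega$.}

{\em Proof}. We may assume that $Y$ is affine. Let $f$ be a resolution, and let $U$ be a contractible Stein neighborhood of $y$. Since $\omega$ is a closed $h$-form, the class of $f^*\omega$ comes from $H^2(Y,\C)$. So it vanishes on $f^{-1}(U)$. As $H^1(f^{-1}(U),\O) = 0$, we have $f^*\omega = d\theta$ there, with $\theta$ holomorphic. Near $y$ we can write $\theta = \sum h_i\vartheta_{A_i}$ by Proposition (1.4), where the $h_i$ are non-zero holomorphic functions and the $A_i$ are algebraic. The matrix $\bigoplus h_iA_i \oplus \bigoplus y_kE$ gives the embedding. Q.E.D.

\begin{center}
{\bf 2. Poisson deformations in the Brieskorn-Slodowy diagram}
\end{center}

The relative symplectic form of $\X \to \h$ has non-zero periods, so it has no primitive. It has, however, a twisted primitive, and we first show that such objects come from matrices. Until the end of the proof of Proposition (2.4) we work under the following assumption.

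{\bf Assumption}: {\em $Z = \Spec R$ is a klt cone, $f: \tilde{Z} \to Z$ is an equivariant projective resolution, and $L_1,\dots,L_r$ are line bundles on $\tilde{Z}$. The functions $\lambda_1,\dots,\lambda_r \in R$ have weight $1$ and are linearly independent over $\Q$. Every non-zero $\Q$-linear combination of them has an irreducible zero set. Finally, we are given a twisted 1-form $\theta$ of type $\sum \lambda_j \otimes L_j$ on $\tilde Z$.}

Here a {\em twisted 1-form} of this type assigns a 1-form $\theta_e$ to each system $e = (e_j)$ of local frames of the $L_j$. It is compatible with restrictions, and for units $u_j$ it satisfies
$$\theta_{(u_je_j)} = \theta_{(e_j)} + \sum \lambda_j\, d\log u_j.$$
Its existence shows that
\begin{equation}\label{euler}
\sum \lambda_jc_1(L_j) = 0 \quad \text{in } M := H^1(\tilde{Z},\Omega^1).
\end{equation}

Put $V := \C^r$, with standard basis $v_j$, and regard $\lambda = (\lambda_j)$ as a map $Z \to V$. The lattice $\Lambda := \bigoplus \mathbf{Z}\lambda_j$ consists of linear forms on $V$, and $M$ is a $\C[V]$-module. Extend $v_j \mapsto L_j$ to a linear map $v \mapsto L_v$ from $V_{\Q}$ to $\Pic(\tilde{Z})\otimes\Q$.

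{\bf Lemma (2.1)}. {\em There is a finite set $\Delta \subset \Lambda - \{0\}$ with the following property. Let $z \in Z$, and let $v \in V_{\Q}$ be annihilated by all $\alpha \in \Delta$ which vanish at $\lambda(z)$. Then a multiple of $L_v$ is trivial over a Zariski neighborhood of $z$.}

{\em Proof}. A curve $C \subset f^{-1}(z)$ gives the linear form $\sum (L_j\cdot C)\lambda_j$. This form vanishes at $\lambda(z)$, by the restriction of (\ref{euler}) to $C$. Let $N_z$ be the $\Q$-span of these forms. Since $Z$ has rational singularities, $H_2(f^{-1}(z),\Q)$ is spanned by curves, and a line bundle of degree zero on all these curves has a power which is trivial over a neighborhood of $z$ ([Ko-Mo], (12.1.4)). The neighborhood may be taken Zariski open, since the condition says that the direct image is invertible at $z$ and generates the line bundle along the fibre. The map $f$ is topologically locally trivial over the strata of a finite stratification of $Z$. So only finitely many spaces $N_z$ occur. Let $\Delta$ contain a basis of each of them. Q.E.D.

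Let $H_{\alpha} \subset V$ be the hyperplane defined by $\alpha \in \Delta$. A {\em flat} is an intersection of such hyperplanes; we include $V$ itself. The next lemma selects the eigenvalues $\chi$ of the matrix which we are looking for, and the determinants $L_{c_{\chi}}$ of its eigenbundles.

{\bf Lemma (2.2)}. {\em There are vectors $c_{\chi} \in V_{\Q}$ $(\chi \in \Lambda)$, almost all zero, such that

{\rm (i)} $\sum \chi \otimes c_{\chi} = \sum \lambda_j \otimes v_j$;

{\rm (ii)} for $\alpha \in \Delta$, the sum of $\alpha(c_{\chi})$ over all $\chi$ with a given restriction to $H_{\alpha}$ is zero;

{\rm (iii)} $\sum \chi^n c_1(L_{c_{\chi}}) = 0$ in $M$ for all $n \geq 0$.}

{\em Proof}. Put $\epsilon := \sum \lambda_j \otimes v_j$. Define $\kappa: \C[V] \otimes V \to M$ by $\kappa(b \otimes v_j) = b\,c_1(L_j)$. Then $\kappa(\epsilon) = 0$. For a flat $F$ with ideal $I_F$, put
$$D_F := \C[V]\epsilon + \C[V] \otimes F + I_F^k \otimes V.$$
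We claim that $\kappa$ vanishes on $\bigcap_F D_F$ if $k$ is large. By primary decomposition, the image of $\kappa$ embeds in a finite sum of quotients $M'$, each of which has a single associated prime $\mathfrak{q}$. Let $F$ be the intersection of the $H_{\alpha}$ with $\alpha \in \mathfrak{q}$. Then $I_F^kM' = 0$ for large $k$. For $v \in F_{\Q}$, Lemma (2.1) shows that $c_1(L_v)$ is killed by a power of $\prod_{\alpha \notin \mathfrak{q}}\alpha$. This product is not a zero divisor on $M'$. So $D_F$ maps to zero in $M'$, and the claim follows. Fix such a $k \geq 1$.

The completion of the group ring $\Q[\Lambda]$ at its augmentation ideal is $\Q[[\lambda_1,\dots,\lambda_r]]$, with $\chi \in \Lambda$ corresponding to $\exp\chi$. For a flat $F$, take a basis $\beta_i$ of $\Lambda \cap I_F$ and vectors $w_i \in V_{\Q}$ with $\beta_i(w_j) = \delta_{ij}$. Then $\epsilon \equiv \sum \beta_i \otimes w_i$ modulo $\C[V] \otimes F$. The elements $\exp\beta_i - 1$ generate $I_F$ in the completion. Moreover, $\beta_i$ is congruent modulo $I_F^k$ to a polynomial in $\exp\beta_i$, namely a truncated logarithm. Hence the completion of $D_F$ (taken over $\Q$) is the completion of a submodule $D'_F \subset \Q[\Lambda] \otimes V_{\Q}$.

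Completion is flat, so it commutes with finite intersections. Thus $\epsilon$ lies in the completion of $\bigcap_F D'_F$. We can therefore find
$$\Phi = \sum \exp\chi \otimes c_{\chi} \in \bigcap_F D'_F$$
which agrees with $\epsilon$ up to terms of degree at least $2$. The terms of degree $1$ give (i). Each $D_F$ is graded, so it contains every homogeneous part $\frac{1}{n!}\sum \chi^n \otimes c_{\chi}$ of $\Phi$. This gives (iii). Taking $F = H_{\alpha}$, we see that $\sum \alpha(c_{\chi})\exp\chi$ vanishes on $H_{\alpha}$. This gives (ii), by the linear independence of exponentials. Q.E.D.

Write $L_{\chi} := L_{c_{\chi}}$ and $q := \prod_{c_{\chi} \neq 0}(1-s\chi)$. Let $S_0$, $S$ and $\tilde{S}$ be the open sets $\{q \ne 0\}$ in $V \times \mathbf{A}^1$, $Z \times \mathbf{A}^1$ and $\tilde{Z} \times \mathbf{A}^1$. Then $S$ is affine and klt. A unit $u$ has a class $\{u\}$ in $H^1(-,\Q(1))$. We put
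$$\tilde{\xi} := \sum_{\chi} \{1-s\chi\} \cup c_1(L_{\chi}) \in H^3(\tilde{S},\Q(2)).$$
The line bundles $L_{\chi}$ do not descend to $S$ in general, but this sum does.

{\bf Lemma (2.3)}. {\em The class $\tilde{\xi}$ is the pull-back of an element of $K_1^{(2)}(S)$.}

{\em Proof}. (i) We first descend $\tilde{\xi}$ to $H^3(S,\Q(2))$. We use the categories $DM_{cdh}(T,\Q)$ of [C-D]. They satisfy localization (ibid., Theorem 5.11), and $\Hom(\Q,\Q(j)[i]) = H^i(T,\Q(j))$ in them. A complex of Zariski sheaves of $\Q$-vector spaces on $T$ defines a motive: the constant sheaf on an open subset, extended by zero, goes to the motive of that subset. This functor is exact and commutes with pull-backs. By localization, a closed subset $F \subset T$ satisfies $\Hom(\Q,\Q_F(1)[i]) = H^i(F,\Q(1))$. This group is zero for $i \le 0$. It follows that $\Hom(\Q,\Q_U(1)) = 0$ for every locally closed subset $U \subset T$.

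Define sheaves $\mathcal{F}$ and $\mathcal{G}$ on $V$ by the exact sequence
$$0 \to \mathcal{F} \to V_{\Q} \stackrel{(\alpha)}\longrightarrow \bigoplus_{\alpha \in \Delta}\Q_{H_{\alpha}} \to \mathcal{G} \to 0,$$
where $V_{\Q}$ is the constant sheaf. We use the same letters for their pull-backs. The sheaf $\mathcal{G}$ is a successive extension of sheaves $\Q_U$, so $\Hom(\Q,\mathcal{G}(1)) = 0$ on $S_0$. Consider
$$\sum c_{\chi} \otimes \{1-s\chi\}: \Q \to V_{\Q}(1)[1] \quad \text{on } S_0.$$
Its image in $\bigoplus\Q_{H_{\alpha}}(1)[1]$ is zero by Lemma (2.2)(ii). By the vanishing for $\mathcal{G}$, its image in $(V_{\Q}/\mathcal{F})(1)[1]$ is also zero. So it lifts to a morphism $u: \Q \to \mathcal{F}(1)[1]$.

On the other hand, the $L_j$ define a morphism $V_{\Q} \to Rf_*(\O^*_{\tilde Z} \otimes \Q)[1]$ in the derived category of Zariski sheaves on $Z$. The induced map $\mathcal{F} \to R^1f_*(\O^*_{\tilde Z} \otimes \Q)$ is zero by Lemma (2.1). Since $f_*\O^*_{\tilde Z} = \O^*_Z$, the restriction of this morphism to $\mathcal{F}$ factors through $(\O^*_Z \otimes \Q)[1]$. By the first Chern class we obtain a morphism of motives $c: \mathcal{F} \to \Q(1)[2]$ on $Z$. On $\tilde{Z}$ it becomes the restriction of $v \mapsto c_1(L_v)$.

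Pull $u$ and $c$ back to $S$ and compose them. We get $\xi \in H^3(S,\Q(2))$ whose pull-back is $\tilde{\xi}$. Since $\tilde{\xi}$ vanishes at $s = 0$, we may subtract from $\xi$ the pull-back of $\xi\vert_{s=0}$. Thus we assume $\xi\vert_{s=0} = 0$.

(ii) By Lemma (1.3) it remains to prove $o(\xi) = 0$. The map $\tilde{S} \to S$ is an $h$-covering, and all its fibre powers have rationally chain connected fibres over $S$. So its \v{C}ech complex for $\Omega^1_h$ comes from a constant cosimplicial group. It follows that the map
$$H^1_h(S,\Omega^1) \to H^1(\tilde{S},\Omega^1) = M[s,q^{-1}] \subset M[[s]]$$
is injective. For the equality we used $H^1(\tilde{Z},\O) = 0$.

Regard $o(\xi)$ as a power series in $s$. Its constant term is zero. By Lemma (1.3), we have $d(o(\xi)) = \pm\sum d\log(1-s\chi) \wedge c_1(L_{\chi})$ in $H^1(\tilde{S},\Omega^2)$. The coefficient of $ds$ gives
$$\frac{\partial\, o(\xi)}{\partial s} = \pm\sum_{n \geq 0}s^n\sum_{\chi}\chi^{n+1}c_1(L_{\chi}).$$
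This is zero by Lemma (2.2)(iii). Hence $o(\xi) = 0$. Q.E.D.

{\bf Proposition (2.4)}. {\em There are a matrix $A$ over $R$, homogeneous of weight $1$ and with eigenvalues in $\Lambda_{\Q}$, and a form $\eta \in \Omega^1_h(Z)$, such that on a dense open set
$$\theta_e = \vartheta(g) + \eta + \sum \mu_k\,d\log u_k.$$
Here $g$ is a triangularization of $A$, the $\mu_k$ lie in $\Lambda_{\Q}$, and the $u_k$ are rational functions.}

{\em Proof}. By Lemma (2.3) there is an invertible matrix $a(z,s)$ over $R[s,q^{-1}]$ whose class pulls back to a non-zero multiple of $\tilde{\xi}$. Since $q(s\cdot z,1) = q(z,s)$, the matrix $a'(z,s) := a(s\cdot z,1)$ is again invertible on $S$. For large $k$, the matrix $q^ka'$ is a polynomial in $s$ whose coefficient of $s^j$ has weight $j$. Its constant term is an invertible constant matrix. Divide by this term and apply Higman's trick. We obtain a homogeneous matrix $A$ of weight $1$ such that $1-sA$ and $a'$ have the same class in $K_1^{(2)}(S)$. Here we used that units have Adams weight $1$. The determinant of $1-sA$ divides a power of $q$. So each eigenvalue of $A$ is $0$ or one of the $\chi$ with $c_{\chi} \neq 0$.

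Let $Z' \subset Z$ be the open set over which $f$ is an isomorphism. Let $Z^0 \subset Z'$ be the open set where these finitely many functions take distinct values. Both are smooth and $\C^*$-stable. On $Z^0$ the matrix $A$ has generalized eigenbundles $E_{\chi}$. The nilpotent part of $A$ does not affect $K_1$ on a smooth variety, by homotopy invariance. So the class of $1-sA$ over $Z^0$ is $\sum [E_{\chi}]\cdot[1-s\chi]$, and its part of weight $2$ is $\pm\sum\{1-s\chi\} \cup c_1(E_{\chi})$.

On the other hand, over $Z^0 \times \{s \neq 0\}$ the class of $a'$ is a non-zero multiple of $\sum\{1-s\chi\} \cup c_1(L_{\chi})$, because $\Pic(Z^0 \times \C^*) = \Pic(Z^0)$. We compare residues along the disjoint divisors $\{s\chi = 1\} \cong Z^0$. This gives an integer $m \neq 0$ such that
$$\det E_{\chi} = mL_{\chi} \quad \text{in } \Pic(Z^0) \otimes \Q \quad \text{for all } \chi \neq 0.$$

A complete $A$-invariant flag at the generic point extends to an open set $Z'' \subset Z'$ whose complement in $Z$ has codimension at least $2$. Let $D_{\chi}$ be the product of its graded pieces with eigenvalue $\chi$. It agrees with $\det E_{\chi}$ over $Z^0$. By Assumption, each prime divisor in $Z - Z^0$ is the support of a principal divisor. Hence $D_{\chi} = mL_{\chi}$ in $\Pic(Z'') \otimes \Q$ for $\chi \ne 0$. By Lemma (2.2)(i),
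$$\frac{1}{m}\sum \chi \otimes D_{\chi} = \sum \lambda_j \otimes L_j \quad \text{in } H^1(Z'',\Lambda_{\Q} \otimes \O^*).$$

Replace $A$ by $A/m$. By (\ref{change}), the forms $\vartheta(g)$ for local frames $g$ adapted to the flag make up a twisted 1-form, whose type is the left side. The type of $\theta$ is the right side. So the differences $\theta_e - \vartheta(g)$ glue, after a correction by the image of a $0$-cochain under $\mu \otimes u \mapsto \mu\,d\log u$. The result is a 1-form $\eta$ on $Z''$. It is an $h$-form on $Z$, because $Z$ is klt. Q.E.D.

We now return to the diagram (\ref{nam}). Let $\ell$ be the weight of $\omega$, and write $\omega$ also for the relative symplectic forms. From now on put $Z := \Y \times_{\h/W} \h$. We use the following facts ([Na 1], Theorem 5.5; [Na 2], Theorem (1.1); [Na 3], \S 2 and Remark 10). The group $W$ is a reflection group. Linear functions on $\h$ have weight $\ell$. The map $\X \to Z$ is projective and birational, and $\X \to \h$ is a locally trivial deformation of $X$.

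The cone $Z$ is flat over $\h$ with central fibre $Y$. So $Z$ and all its fibres over $\h$ are irreducible, with rational Gorenstein singularities. The singular locus of $X$ has codimension at least $4$ [Na 4]. Hence the same holds for the complement of the locus $\X^0 \subset \X$ where $\X \to \h$ is smooth. The variety $\X$ is $\Q$-factorial along $X$ by [Ko-Mo], (12.1.8)--(12.1.10), and then everywhere by the $\C^*$-action.

{\bf Lemma (2.5)}. {\em There are line bundles $L_j$ on $\X$, linear functions $\lambda_j$ on $\h$ which are linearly independent over $\Q$, and a twisted 1-form $\theta$ of type $\sum \lambda_j \otimes L_j$ on $\X^0$, such that $d\theta_e = \omega$ on the fibres.}

{\em Proof}. We first recall why $H^2(\X^0,\C)$ is spanned by divisor classes. Take an equivariant projective resolution $\tilde{\X} \to \X$, and let $F \subset \tilde{\X}$ be the fibre over the vertex of $Z$. By the codimension bound, $H^2(\X^0) = IH^2(\X)$. So the restriction $H^2(\tilde{\X}) \to H^2(\X^0)$ is surjective by the decomposition theorem. By the $\C^*$-action, $H^2(\tilde{\X}) = H^2(F)$. This Hodge structure is pure, since $\tilde{\X}$ is smooth and $F$ is projective. It is of type $(1,1)$ by the exponential sequence, since $Z$ has rational singularities. Now apply the Lefschetz $(1,1)$-theorem on a smooth compactification of $\tilde{\X}$.

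Let $\mathcal{H}^i$ be the $i$-th hypercohomology of the algebraic de Rham complex $\Omega^{\bullet}_{\X^0/\h}$. As $\X$ is Cohen-Macaulay, we have $H^i(\X^0,\O) = H^i(\X,\O) = 0$ for $i = 1,2$. The groups $H^0$ and $H^1$ of each $\Omega^p_{\X^0/\h}$ are finite $\O(Z)$-modules, by Grothendieck's finiteness theorem. So the weights of $\mathcal{H}^i$ are bounded below for $i \le 2$.

The Gauss-Manin derivatives along constant vector fields lower the weights, so they are locally nilpotent. Therefore $\mathcal{H}^i = \C[\h] \otimes (\mathcal{H}^i)^{\nabla}$ for $i \le 2$. The Leray spectral sequence then gives $(\mathcal{H}^2)^{\nabla} = H^2(\X^0,\C)$, which has weight $0$. Since $\omega$ has weight $\ell$ and $\X$ is $\Q$-factorial, we get
$$[\omega] = \sum \lambda_jc_1(L_j) \quad \text{in } \mathcal{H}^2,$$
with $\lambda_j$ linear and $L_j \in \Pic(\X)$. If the number of terms is minimal, the $\lambda_j$ are linearly independent over $\Q$.

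Since $H^1(\X^0,\O) = 0$, the same equality holds in the hypercohomology of $\Omega^{\geq 1}_{\X^0/\h}$. In terms of \v{C}ech cochains, it provides relative forms $\theta_e$ with the required properties (up to the sign convention for $c_1$). Lift them locally to absolute forms. The failure of the transformation rule is a cocycle with values in $\O \otimes \h^*$. It can be removed, again because $H^1(\X^0,\O) = 0$. Q.E.D.

{\bf Theorem (2.6)}. {\em Let $Y$ be any conical symplectic variety. There is a closed embedding $A: \Y \to \mathfrak{gl}_N$, homogeneous of weight $\ell$, with the following properties.

{\rm (i)} The polynomial $\det(t-A)$ has coefficients in $\C[\h]^W$. Its roots are linear functions on $\h$, and they span $\h^*$. In particular, its Galois group over $\C(\h/W)$ is $W$.

{\rm (ii)} For every $b \in \h/W$, a dense open subset of $\Y_b$ is mapped into a single adjoint orbit $O_b$, and $A^*\omega_{O_b}$ is the symplectic form of $\Y_b$. The orbit $O_0$ is nilpotent.

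{\rm (iii)} If $X$ is smooth, then $A$ lifts, for some parabolic subgroup $P$, to a $\C^*$-equivariant closed embedding $\X \to G \times^P r(\p)$. This embedding lies over a linear embedding $\h \to \k(\p)$, and it preserves the relative symplectic forms.}

{\em Proof}. Let $\Gamma \subset \C^*$ be the group of $\ell$-th roots of unity. The quotient $Z/\Gamma$ is a klt cone for $\C^*/\Gamma$, and the $\lambda_j$ of Lemma (2.5) have weight $1$ on it. Replacing $L_j$ by $L_j^{\ell}$ and $\lambda_j$ by $\lambda_j/\ell$, we may assume that the $L_j$ come from $\X/\Gamma$. Average $\theta$ over $\Gamma$. For frames $e$ on the klt variety $\X/\Gamma$, the forms $\theta_e$ then descend to $h$-forms. Hence they pull back to an equivariant projective resolution of $\X/\Gamma$. A non-zero linear function on $\h$ has an irreducible zero set in $Z$, since $Z \to \h$ is flat with irreducible fibres. Thus Assumption holds for $Z/\Gamma$.

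Let $A_1$ and $\eta$ be given by Proposition (2.4), and pull them back to $Z$. If a matrix $A$ on $Z$ has its eigenvalues in $\h^*$, then each fibre over $\h$ meets only finitely many adjoint orbits. So a dense open subset of the fibre is mapped into one orbit. Let $\omega_A$ denote the pull-back of its Kostant-Kirillov form. The terms $\mu_k\,d\log u_k$ are closed on the fibres. By Lemma (1.2), we therefore have $\omega = \omega_{A_1} + d\eta$ on the general fibres.

Both $\omega$ and $\omega_{A_1}$ have weight $\ell$, so we may replace $\eta$ by its part of weight $\ell$. Proposition (1.4), applied on $Z/\Gamma$, gives a homogeneous nilpotent matrix $A_2$ with $\vartheta_{A_2} = \eta$. Let $A_3$ be a diagonal matrix whose entries span $\h^*$. Then $A_4 := A_1 \oplus A_2 \oplus A_3$ is homogeneous of weight $\ell$ on $Z$, and $\omega_{A_4} = \omega$ on the general fibres.

Next we descend to $\Y$. Choose a homogeneous basis of $\C[\h]$ over $\C[\h]^W$. It is also a basis of $\O(Z)$ over $\O(\Y)$. By restriction of scalars, $A_4$ becomes a homogeneous matrix $A_5$ over $\O(\Y)$. Let $\lambda \in \h$ be general, with image $b$. On $\Y_b$, the matrix $A_5$ is conjugate by a constant matrix to $\bigoplus_{w \in W}A_4\vert_{Z_{w\lambda}}$. Hence $\omega_{A_5} = |W|\,\omega$ on the general fibres. With homogeneous generators $y_k$ of $\O(\Y)$, put
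$$A := |W|^{-1}A_5 \oplus \bigoplus_k y_kE.$$
This is a closed embedding. It satisfies (i), and it satisfies (ii) for general $b$.

Now let $\lambda \in \h$ be arbitrary. If $\h \neq 0$, take a general line $T \subset \h$ through $\lambda$. The fibre $Z_{\lambda}$ is a divisor of $Z_T$, and $Z_T \to T$ is smooth at its generic point. Since $G/B$ is proper, $A$ has a triangularization $g$ on an open subset of $Z_T$ which meets $Z_{\lambda}$. By Lemma (1.2), the relative form $d\vartheta(g)$ restricts to $\omega_A$ on each fibre. It agrees with $\omega$ on the general fibres, and hence on $Z_{\lambda}$. This proves (ii). All eigenvalues vanish over $0$, so $O_0$ is nilpotent.

Finally, assume that $X$ is smooth. Then $\X \to Z$ is a projective resolution. Apply Lemma (1.5) with $p = \det(t-A)$. The companion matrix $C_p$ is homogeneous and is defined over $\h/W$, so adding copies of it preserves (i) and (ii). We also add a zero matrix on $\O^{a+1}$, together with an equivariant line subbundle which defines a closed embedding $\X \to Z \times \mathbf{P}^a$. We take this line bundle as the first step of the flag.

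The matrix and its flag define an equivariant map $\X \to G \times^P r(\p)$, where $\tau \in \C^*$ acts by $[g,x] \mapsto [\gamma(\tau)g,\tau^{\ell}x]$. It lies over the linear map $\h \to \k(\p)$ given by the eigenvalues, which is injective by (i). The matrix, the eigenvalues and the first step of the flag recover the closed embedding $\X \to \Y \times \h \times \mathbf{P}^a$. So our map is a closed embedding. The relative symplectic form of $G \times^P r(\p)$ is $d\tr(xg^{-1}dg)$. By Lemma (1.2) and (ii), its pull-back equals $\omega$ on a dense subset of $\X$, and hence everywhere. Q.E.D.

{\bf Remark}. Every symplectic singularity is formally isomorphic to a conical one, by the solution of Kaledin's conjecture in [X-Z]. So the hypothesis of Theorem (2.6) excludes no formal type of symplectic singularity. We do not claim that the general orbit $O_b$ is semisimple; the image of $\h$ may lie in root hyperplanes of $\k(\p)$.

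{\bf Example (2.7)}. Let $Y$ be the surface singularity of type $A_{n-1}$. In Slodowy's construction, $A$ is the inclusion of the subregular slice in $\mathfrak{sl}_n$. The functions $\chi$ of Lemma (2.2) can then be taken to be the weights of the standard representation, and the $L_{\chi}$ to be the graded pieces of the tautological flag. Thus Lemma (2.2) provides, for a general $Y$, a substitute for the character of a representation.

Theorem (2.6) applies equally to the quotient $\C^{2n}/H$ by any finite subgroup $H \subset Sp_{2n}$, whether or not it has a crepant resolution. Part (iii) shows that every projective crepant resolution of a conical symplectic variety is a closed symplectic submanifold of the cotangent bundle of a flag variety, and that the embedding extends over the whole universal Poisson deformation. This includes the Hilbert schemes of points on $\C^2$ and on the minimal resolutions of ADE singularities.

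\begin{center}
{\bf References}
\end{center}

[Be] Beauville, A.: Symplectic singularities, Invent. Math. {\bf 139} (2000), 541-549

[Br] Brieskorn, E.: Singular elements of semi-simple algebraic groups, Actes du Congr\`es International des Math\'ematiciens (Nice, 1970), Tome 2, 279-284

[C-D] Cisinski, D.-C., D\'eglise, F.: Integral mixed motives in equal characteristic, arXiv:1410.6359

[CHWW] Corti\~nas, G., Haesemeyer, C., Walker, M., Weibel, C.: Bass' $NK$ groups and $cdh$-fibrant Hochschild homology, Invent. Math. {\bf 181} (2010), 421-448

[E-M] Elmanto, E., Morrow, M.: Motivic cohomology of equicharacteristic schemes, arXiv:2309.08463

[GKKP] Greb, D., Kebekus, S., Kov\'acs, S., Peternell, T.: Differential forms on log canonical spaces, Publ. Math. IH\'ES {\bf 114} (2011), 87-169

[H-J] Huber, A., J\"order, C.: Differential forms in the h-topology, arXiv:1305.7361

[H-M] Hacon, C., McKernan, J.: On Shokurov's rational connectedness conjecture, Duke Math. J. {\bf 138} (2007), 119-136

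[Kj] Kj{\ae}rsgaard, M.: The universal nilpotent cone and a canonical 1-form, arXiv:2611.03311

[Ko-Mo] Koll\'ar, J., Mori, S.: Classification of three-dimensional flips, J. Amer. Math. Soc. {\bf 5} (1992), 533-703

[Kov] Kov\'acs, S.: Rational, log canonical, Du Bois singularities: on the conjectures of Koll\'ar and Steenbrink, Compositio Math. {\bf 118} (1999), 123-133

[LNS] Lehn, M., Namikawa, Y., Sorger, C.: Slodowy slices and universal Poisson deformations, Compositio Math. {\bf 148} (2012), 121-144

[Maf] Maffei, A.: Quiver varieties of type A, Comment. Math. Helv. {\bf 80} (2005), 1-27

[Na 1] Namikawa, Y.: Poisson deformations of affine symplectic varieties, Duke Math. J. {\bf 156} (2011), 51-85

[Na 2] Namikawa, Y.: Poisson deformations of affine symplectic varieties II, Kyoto J. Math. {\bf 50} (2010), 727-752

[Na 3] Namikawa, Y.: Poisson deformations and birational geometry, arXiv:1305.1698

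[Na 4] Namikawa, Y.: A note on symplectic singularities, math.AG/0101028

[No] Nobile, A.: Some properties of the Nash blowing-up, Pacific J. Math. {\bf 60} (1975), 297-305

[Slo] Slodowy, P.: Simple singularities and simple algebraic groups, Lecture Notes in Math. {\bf 815}, Springer-Verlag (1980)

[Ti] Tischler, D.: Closed 2-forms and an embedding theorem for symplectic manifolds, J. Diff. Geom. {\bf 12} (1977), 229-235

[X-Z] Xu, C., Zhuang, Z., Guenancia, H.: Stable degeneration, non-degenerate forms, and Kaledin's conjecture, arXiv:2606.02401

\end{document}
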